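\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Lam}{\Lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\bw}{\mathbf w}
\newcommand{\oop}{o_{\P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\title[The maximum for sparse random matrices]{On the maximum of the characteristic polynomial of sparse random matrices}
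\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be the adjacency matrix of the directed Erd\H os--R\'enyi graph with $n$ vertices and fixed mean degree $d>1$. We prove that with high probability,
\[
\max_{|z|=\sqrt d}\log|\det(z-A)|=\frac n2\log d+\frac12\log n-\Big(\frac34+o(1)\Big)\log\log n .
\]
Although this polynomial has a Poissonian limit outside the circle, its maximum carries Bramson's correction and has no fluctuation of order $\sqrt{\log n}$. The mechanism found by Cook and Gu for Poissonian log-correlated fields, which they expected to extend to sparse matrices, is therefore absent from this model for every $d>1$. The asymptotic is universal for real iid matrices, from bounded degree to the dense case. The proof uses no local law. We embed the determinant in a family of multilinear cycle sums, and obtain barrier estimates from a bounded number of their mixed moments.
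\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}

Two kinds of extremal behavior are known for logarithmically correlated fields that come from random matrices. This paper determines which of them governs a matrix with a bounded average number of nonzero entries per row.

\subsubsection{Gaussian and Poissonian extremes}

For a Haar unitary matrix of size $N$, the log-modulus of the characteristic polynomial has maximum $\log N-\frac34\log\log N+O_\P(1)$ on the unit circle. This was predicted in \cite{FHK} and proved in stages in \cite{ABB,PZ1,CMN,PZ2}. The second term is the correction that Bramson found for branching Brownian motion \cite{Br}.

Cook and Gu \cite{CG} found a different law for sums of periodic functions whose log-frequencies form a Poisson process. The frequencies act as a random environment, as in the branching random walks of \cite{MM}. The maximum then has Gaussian fluctuations as large as the square root of its leading term, and a logarithmic correction strictly larger than Bramson's. Their model is based on random permutation matrices, for which the leading order is due to Cook and Zeitouni \cite{CZ} and a second-order expansion is given in a preprint of Lu \cite{Lu}.

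\subsubsection{Sparse matrices}

Let $A$ be an $n\times n$ matrix of independent Bernoulli$(d/n)$ entries, with $d>1$ fixed. Coste \cite{Co} proved that $\det(I-zA)$ converges in law on the disc $|z|<d^{-1/2}$ to an analytic function built from independent Poisson variables. It follows that all eigenvalues but one have modulus at most $\sqrt d+o(1)$. The boundary value of the limit is his \emph{Poisson holomorphic chaos}, and he raised the question of large values on the boundary circle.

Cook and Gu name characteristic polynomials of sparse matrices as a class where they expect their mechanism to appear; see the abstract and the introduction of \cite{CG}. Convergence on compact subsets of the disc cannot decide this. It involves only cycles of bounded length in the graph, whereas the maximum on the circle depends on cycles of all lengths up to $\sqrt n$.

\subsection{Main result}

We write $\oop(1)$ for a quantity tending to zero in probability.

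\begin{theorem}\label{thm:ER}
Fix $d>1$ and let $A$ have independent Bernoulli$(d/n)$ entries. Then
\[
\max_{|z|=\sqrt d}\log|\det(z-A)|=\frac n2\log d+\frac12\log n-\Big(\frac34+\oop(1)\Big)\log\log n .
\]
\end{theorem}

After the term $\frac n2\log d$ is removed, this is the expansion for a Haar unitary matrix of size $\sqrt n$. The centering is deterministic and its constants do not depend on $d$. Thus neither feature of the Poissonian mechanism is present.

Theorem \ref{thm:ER} is a case of a universality theorem in which the entry distribution may vary freely with $n$.

\begin{assumption}\label{assu}
The entries of the $n\times n$ matrix $X$ are independent copies of a real random variable $\xi=\xi^{(n)}$ with $\E\xi=0$, $\E\xi^2=1/n$ and $|\xi|\le\kappa$, for a fixed $\kappa<1$.
\end{assumption}

\begin{theorem}\label{thm:main}
Let $X$ satisfy Assumption \ref{assu}, let $\mathsf J$ be the all-ones matrix, and let $\mu=\mu_n$ be any real sequence. Then
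\[
\max_{|z|=1}\log\Big|\det\Big(z-X-\frac\mu n\mathsf J\Big)\Big|=\log(1+|\mu|)+\frac12\log n-\Big(\frac34+\oop(1)\Big)\log\log n .
\]
\end{theorem}

This covers Bernoulli$(d/n)$ matrices for all $1+\eps\le d\le n/2$, on the circle of radius $\sqrt{d(1-d/n)}$. It also covers the real Ginibre ensemble:

\begin{cor}\label{cor:dense}
Let $M$ have iid real entries with a fixed law of mean $0$, variance $1$ and finite fourth moment. Then
\[
\max_{|z|=1}\log|\det(z-M/\sqrt n)|=\frac12\log n-\Big(\frac34+\oop(1)\Big)\log\log n .
\]
\end{cor}

\subsection{Questions for related fields}

Our precision is that of \cite{CG}; we do not prove tightness. We expect the centered maximum in Theorem \ref{thm:ER} to converge to a randomly shifted Gumbel law, with the Poisson variables entering only through the shift. We also expect the theorem to hold for a sum of $d\ge2$ independent permutation matrices, the model of \cite{CLZ}. Our proof needs independent entries and does not apply there.

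\subsection{Related literature}

For dense non-Hermitian matrices, the leading order of the maximum in the bulk was found by Lambert \cite{La} for the Ginibre ensemble and by Cipolloni and Landon \cite{CL1} for iid matrices. Multiplicative chaos limits in the dense case are studied in \cite{CL2,CFG}. We know of no earlier asymptotic for the maximum of an iid matrix of bounded degree.

Our starting point is the orthogonality of the coefficients of $\det(I-zX)$. Bordenave, Chafa\"i and Garc\'ia-Zelada \cite{BCG}, inspired by \cite{BZ}, used it to prove convergence outside the spectrum, and it also underlies \cite{Co}. Expansions in centered cycle counts appear in \cite{ALR,Ba}. Counting overlapping paths through their branch points is standard in the moment method; see \cite{FS}. The barrier method is Bramson's, and its use for polynomials on the circle follows \cite{PZ1,CMN}.

\subsection{Organization}

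Section \ref{sec:ideas} outlines the argument and states the main estimates. Sections \ref{sec:upper} and \ref{sec:lower} deduce the upper and lower bounds for $\mu=0$. The estimates are proved in Sections \ref{sec:moments}--\ref{sec:barrier}. Appendix \ref{sec:mean} adds the mean and completes the proofs of the results above.

\subsection{Notation}

Assumption \ref{assu} is in force throughout, and $n$ is large. Constants $c,C>0$ may depend on $\kappa$ and on other parameters declared fixed. An event holds a.a.s.\ if its probability tends to one. Put
\[
T=\tfrac12\log n,\quad \Lam=\log T,\quad L=\Lam^{1.8},\quad U=\exp(\Lam^{1.6}),\quad K=10\sqrt{n\Lam},\quad N_1=e^{T-L}.
\]
A quantity is \emph{negligible} if it is $O(U^{-c})$. Note that $T=U^{o(1)}$ and $U=e^{o(L)}$.

\subsubsection*{Cycle sums}
A \emph{cycle} $\gamma$ is a directed cycle with distinct vertices in $[n]$, loops included. Its length is $|\gamma|$, and $X_\gamma$ is the product of the entries along it. A \emph{family} $\mathcal C$ is a set of vertex-disjoint cycles, possibly empty, and $|\mathcal C|$ is its total length. Then
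\[
q(z):=\det(I-zX)=\sum_{\mathcal C}\prod_{\gamma\in\mathcal C}(-z^{|\gamma|}X_\gamma)=:\sum_kc_kz^k .
\]
Distinct families give orthogonal monomials, and there are $(n)_k=n!/(n-k)!$ families of length $k$. Hence
\begin{equation}\label{ck}
\E c_k^2=(n)_k/n^k\le e^{-k(k-1)/2n}.
\end{equation}

Fix $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$, with
\[
\chi(x)=\int e^{isx}\hat\chi(s)\,ds,\qquad|\hat\chi(s)|\le Ce^{-\sqrt{|s|}}.
\]
For example, convolve an indicator with a bump function of Gevrey order $3/2$.

A \emph{weight} is a complex sequence $w(\ell)$, $1\le\ell\le2K$. We use the bilinear form $\ip ab=\sum_\ell a(\ell)b(\ell)/\ell$ and the norm $\|a\|=\ip a{\bar a}^{1/2}$. Define
\[
Z(w)=\sum_{\mathcal C}\chi(|\mathcal C|/K)\prod_{\gamma\in\mathcal C}w(|\gamma|)X_\gamma,\qquad Y(w)=\frac{d}{d\alpha}Z(\alpha w)\Big|_{\alpha=0}.
\]
Then $Z(0)=1$, $\overline{Z(w)}=Z(\bar w)$, and $Y$ is linear.

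Let $\one_{s,t}$ be the indicator of $e^s\le\ell<e^t$, and put
\[
w_\theta(\ell)=-e^{i\ell\theta},\qquad a_\theta=2\re w_\theta,\qquad\Theta=[1,2].
\]
For $0\le s<t\le T$, partial summation gives
\begin{gather}
\|a_\theta\one_{s,t}\|^2=2(t-s)+O\Big(\frac{e^{-s}}{|\sin\theta|}\Big),\qquad \ip{w_\theta\one_{s,t}}{w_\theta}=O\Big(\frac{e^{-s}}{|\sin\theta|}\Big),\label{cov1}\\
\ip{a_\theta\one_{s,t}}{a_{\theta'}}=O\Big(\frac{e^{-s}}{|\theta-\theta'|}\Big)\qquad(\theta,\theta'\in\Theta).\label{cov2}
\end{gather}

\section{Some ideas of the proof}\label{sec:ideas}

\subsection{Outline}

A random permutation has about $1/\ell$ cycles of length $\ell$. Each dyadic scale therefore contains a bounded random number of cycles, and these numbers form the environment of \cite{CG}. The sparse digraph has about $d^\ell/\ell$ cycles of length $\ell$, so one may hope that all but the first few scales are Gaussian. The obstacle is that the same $O(n)$ edges generate all of these cycles. Moreover, moments of $\operatorname{tr}X^\ell$ for $\ell\gg\log n$ are dominated by rare dense subgraphs.

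We use no traces. The sums $Z(w)$ are multilinear, so in a product of $r$ of them each edge is used at most $r$ times. For fixed $r$ we compute the expectation of such a product with small relative error. The answer agrees with the guess
\[
Z(a)\approx\exp\big(Y(a)-\tfrac12\ip aa\big),
\]
where $Y$ is Gaussian with covariance $\ip\cdot\cdot$.

A bounded number of moments suffices to justify the guess, because we know them for every weight. They show that $\alpha\mapsto Z(\alpha a)e^{\alpha^2\ip aa/2}$ is approximately multiplicative, so it is close to the exponential of its linear term. Imaginary weights then give the characteristic function of $Y$. All of this remains valid under the critical change of measure, whose density is itself a product of cycle sums.

The errors are very small for lengths below $N_1$. There we impose a barrier at $O(\Lam^{3/2})$ scales and use Fourier inversion. For longer cycles the errors can exceed the barrier probability, so we estimate those cycles conditionally on the barrier.

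\subsection{The main estimates}

Let $\beta_s=n\E\xi^s$, so that $\beta_2=1$ and $|\beta_s|\le\kappa^{s-2}$. For a tuple $\bw=(w_1,\dots,w_r)$ put
\[
\Psi(\bw)=\sum_\ell\frac1\ell\sum_{S\subset[r],\,|S|\ge2}\beta_{|S|}^\ell\prod_{i\in S}w_i(\ell),\qquad R(\bw)=e^{-\Psi(\bw)}\,\E\prod_{i=1}^rZ(w_i).
\]
Appending a zero weight changes neither quantity. For a fixed $\eps\in(0,\frac1{10})$ write $N=\sqrt n\,T^{-\eps}$.

\begin{prop}[Mixed moments]\label{prop:mom}
Fix $r\ge1$, $B\ge1$ and $\eps$.
\begin{enumerate}
\item[(a)] If $|w_i(\ell)|\le Be^{-\ell/N}$ for all $i,\ell$, then $R(\bw)=1+O(T^{-\eps})$.
\item[(b)] If $|w_i|\le B$ for all $i$, then $|R(\bw)|\le T^C$.
\item[(c)] Suppose that $\bw,\bw'$ agree and are bounded by $B$ for $\ell\ge N_1$, and are bounded by $U^2$ for $\ell<N_1$. Then $|R(\bw)-R(\bw')|\le e^{-cL}$.
\end{enumerate}
\end{prop}

Consider weights $a$ that vanish for $\ell<\Lam^2$. We call $a$ \emph{early} if it also vanishes for $\ell\ge N_1$ and $|a|\le U^2$. We call it \emph{damped} if $|a(\ell)|\le10e^{-\ell/N}$.

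\subsubsection*{Tilted measures}
A \emph{tilt} is a positive deterministic multiple $F$ of $\prod_{i\le r}|Z(w_i)|^2$, where $r\le4$, $|w_i|\le2$, and $\bw=(w_1,\bar w_1,\dots,w_r,\bar w_r)$ satisfies $R(\bw)\ge1/T$. It is \emph{damped} if all $w_i$ are, and then the last condition follows from (a). Write $d\P_F=F\,d\P/\E F$, with expectation $\E_F$. The \emph{shift} of $F$ is $W=2\re\sum_iw_i$. Set
\[
\bar Y(a)=Y(a)-\ip aW,\qquad\cE(a)=Z(a)\exp\big(\tfrac12\ip aa-\ip aW\big).
\]

Take a bounded number of early or damped weights $a_i$, with sum $a_*$. The terms of $\Psi$ that have $|S|\ge3$ and involve some $a_i$ total $O(U^C\kappa^{\Lam^2})$. Therefore
\begin{equation}\label{tiltmom}
\E_F\prod_i\cE(a_i)=\exp\big(\tfrac12\ip{a_*}{a_*}+O(e^{-L})\big)\,\frac{R(\bw,a_1,a_2,\dots)}{R(\bw)} .
\end{equation}

Given a tilt, say that $a$ is \emph{$\delta$-Gaussian} under a probability measure $\Q$ if
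\[
\Big|\E_\Q\prod_{i=1}^6\cE(a_i)-e^{\ip{a_*}{a_*}/2}\Big|\le\delta
\]
whenever each $a_i$ is $\alpha_ia$ or $\alpha_i\bar a$ with $|\alpha_i|\le1$, and $\|\re a_*\|\le2$. By \eqref{tiltmom} and Proposition \ref{prop:mom}, early weights are $e^{-cL}$-Gaussian under $\P_F$. If $F$ is damped, then damped weights are $O(T^{-\eps})$-Gaussian under $\P_F$.

\begin{lemma}[Exponentiation]\label{lem:exp}
If $a$ is $\delta$-Gaussian under $\Q$, then
\begin{equation}\label{exp}
\Q\big(|\cE(a)e^{-\bar Y(a)}-1|>C\delta^{1/12}\big)\le C(1+\|a\|)^4\delta^{1/12}.
\end{equation}
If moreover $a$ is real, $v\ge\max(1,\|a\|)$ and $x\ge0$, then
\begin{equation}\label{tail}
\Q(|\bar Y(a)|>xv)\le Ce^{-2x}+C\delta^{1/12}.
\end{equation}
\end{lemma}

Let $\cL(a)$ be the event $|\cE(a)e^{-\bar Y(a)}-1|\le\frac12$. It does not depend on the tilt, and on it
\begin{equation}\label{logZ}
\log|Z(a)|=Y(\re a)-\tfrac12\re\ip aa+O(1).
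\end{equation}

For an interval $I\subset[-\Lam^5,\Lam^5]$ define the trapezoid $\varphi_I(x)=(1-\Lam^{0.2}\operatorname{dist}(x,I))_+$.

\begin{prop}[Gaussian comparison]\label{prop:gauss}
Let $F$ be a tilt. Take $O(\Lam^{3/2})$ real early weights $b_k$ with $|b_k|\le2$, and intervals $I_k\subset[-\Lam^5,\Lam^5]$. Let $(G_k)$ be a centered Gaussian vector with $\E G_jG_k=\ip{b_j}{b_k}+O(e^{-L/3})$, and put
\[
\Phi=\prod_k\varphi_{I_k}(\bar Y(b_k)),\qquad p=\E\prod_k\varphi_{I_k}(G_k).
\]
\begin{enumerate}
\item[(a)] $\E_F\Phi-p$ is negligible.
\item[(b)] Suppose $p\ge T^{-2}$, let $d\Q=\Phi\,d\P_F/\E_F\Phi$, and let $\ip a{b_k}=0$ for all $k$. If $a$ is early, it is $\delta$-Gaussian under $\Q$ with $\delta$ negligible. If $a$ and $F$ are damped, the same holds with $\delta=O(T^{-\eps})$.
\end{enumerate}
\end{prop}

\subsubsection*{The barriers}
Let $\rho(t)=\sqrt{\min(t,T-t)}$ and $g(t)=\Lam^{-0.2}\rho(t)$. Using geometric progressions from both ends, choose
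\[
L=t_0<\dots<t_D=T-L,\qquad t_{k+1}-t_k\asymp\Lam^{-1/2}\rho(t_k)^2,\qquad D=O(\Lam^{3/2}).
\]
Write $\rho_k=\rho(t_k)$ and $g_k=g(t_k)$. Then
\begin{equation}\label{gk}
g_0=g_D=\Lam^{0.7},\qquad g_{k+1}\sim g_k\asymp\Lam^{0.05}\sqrt{t_{k+1}-t_k}.
\end{equation}
For $1\le k\le D$ define
\begin{align*}
I_k^+&=[-\Lam^5,\,L^2/\rho_k],&I_{D+1}^+&=[-L^2,L^2],\\
I_k^-&=[-\Lam,\,(\Lam-3g_k)/\rho_k],&I^-_{D+1}&=[-\tfrac32\Lam-1,\,-\tfrac32\Lam+1].
\end{align*}
For a path $x$ on $[L,T-L]$ let
\[
\phi^\pm(x)=\varphi_{I^\pm_{D+1}}(x(t_D))\prod_{k=1}^D\varphi_{I_k^\pm}(x(t_k)/\rho_k).
\]
We apply these functionals to
\[
S_\theta(t)=Y(a_\theta\one_{L,t})-\|a_\theta\one_{L,t}\|^2
\]
and to a Brownian motion $B$ with $B(L)=0$ and variance $2$ per unit time. Put $\Phi_\theta^\pm=\phi^\pm(S_\theta)$ and $p^\pm=\E\phi^\pm(B)$.

Suppose $|\sin\theta|\ge T^{-3}$ and the shift of $F$ equals $a_\theta$ for $e^L\le\ell<N_1$. By \eqref{cov1}, Proposition \ref{prop:gauss} then applies with $\Phi=\Phi_\theta^\pm$ and $p=p^\pm$. The weights are $b_k=a_\theta\one_{L,t_k}/\rho_k$ and $b_{D+1}=a_\theta\one_{L,t_D}$.

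\begin{lemma}[Barrier probabilities]\label{lem:barrier}
We have $p^+\le T^{-3/2+o(1)}$ and $p^-\ge T^{-3/2-o(1)}$.
\end{lemma}

We also need a crude bound for the maximum of a cycle sum.

\begin{lemma}\label{lem:sup}
If $|v|\le1$ and $v(\ell)=0$ for $\ell>M$, where $M\ge1$, then
\[
\E\max_\theta|Z(vw_\theta)|^2\le CM^2,\qquad\E\max_\theta|\partial_\theta Z(vw_\theta)|^2\le CM^4.
\]
\end{lemma}

\begin{proof}
Write $Z(vw_\theta)=\sum_jp_je^{ij\theta}$. By orthogonality, $\E|p_j|^2$ is at most the coefficient of $x^j$ in $\exp\sum_{\ell\le M}x^\ell/\ell$. Taking $x=e^{1/M}$ gives $\sum_je^{j/M}\E|p_j|^2\le CM$. Now apply Cauchy--Schwarz to $\sum|p_j|$ and $\sum j|p_j|$.
\end{proof}

\section{Upper bound}\label{sec:upper}

\begin{prop}\label{prop:upper}
For fixed $\eps>0$, a.a.s.\ $\max_{|z|=1}|q(z)|\le\sqrt n\,T^{-3/4+\eps}$.
\end{prop}

\begin{proof}
Let $\tilde q(\theta)=Z(w_\theta)=\sum_k\chi(k/K)c_ke^{ik\theta}$. By \eqref{ck},
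\[
\E\max_\theta|q(e^{i\theta})-\tilde q(\theta)|\le\sum_{k\ge K}e^{-k(k-1)/4n}\le C\sqrt n\,T^{-20},
\]
so it suffices to bound $\tilde q$. Put $P_k(\theta)=Z(w_\theta\one_{L,t_k})$. By Lemma \ref{lem:sup}, the event
\[
\mathcal B=\{\|P_k\|_\infty\le Te^{t_k}\text{ for }1\le k\le D\}
\]
holds a.a.s.

Fix $\theta$ with $|\sin\theta|\ge T^{-3}$ and let $F=|\tilde q(\theta)|^2$. We have $\E F\asymp\sqrt n$ and $e^{\Psi(w_\theta,\bar w_\theta)}\asymp K$. So $F$ is a tilt, with shift $a_\theta$. We claim that, uniformly in $\theta$,
\begin{equation}\label{up1}
\P_F\big(\mathcal B,\ |\tilde q(\theta)|\ge\sqrt n/T\big)\le T^{-3/2+o(1)}.
\end{equation}
By Proposition \ref{prop:gauss}(a) and Lemma \ref{lem:barrier}, it is enough to show that this event implies $\Phi^+_\theta=1$, apart from a set of negligible $\P_F$-probability.

Let $P_-=Z(-w_\theta\one_{L,t_D})$. By \eqref{exp}, \eqref{logZ} and \eqref{cov1}, we may assume that
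\begin{align*}
\log|P_k(\theta)|&=t_k-L+\tfrac12S_\theta(t_k)+O(1)\qquad(1\le k\le D),\\
\log|P_-|&=2L-T-\tfrac12S_\theta(t_D)+O(1).
\end{align*}
On $\mathcal B$ the first line gives $S_\theta(t_k)\le L^2$ for all $k$.

If $|\tilde q(\theta)|\ge\sqrt n/T$ and $S_\theta(t_D)<-L^2$, the second line gives $|\tilde q(\theta)P_-|^2\ge e^{L^2}$. To see that this is unlikely, consider the six weights in $|\tilde q(\theta)|^4|P_-|^2$. For $e^L\le\ell<N_1$ their pairwise products sum to $1-2\cos2\ell\theta$. The other lengths, and the terms with $|S|\ge3$, contribute $O(L)$ to $\Psi$. Thus $\Psi=T+O(L)$, and Proposition \ref{prop:mom}(b) gives $\E_F|\tilde q(\theta)P_-|^2\le e^{CL}$. By Markov's inequality we may assume $S_\theta(t_D)\ge-L^2$.

Finally, by \eqref{tail} we may assume that $|S_\theta(t_k)|\le\Lam^3\rho_k$ for $t_k\le T/2$, and that $|S_\theta(t_D)-S_\theta(t_k)|\le\Lam^3\rho_k$ for $t_k>T/2$. Then $S_\theta(t_k)/\rho_k\ge-\Lam^5$ for all $k$. Hence $\Phi_\theta^+=1$, and \eqref{up1} follows.

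The excluded angles have measure $O(T^{-3})$, and $\E|\tilde q(\theta)|^2\le C\sqrt n$ for every $\theta$. Therefore
\[
\E\Big[\one_{\mathcal B}\int_0^{2\pi}|\tilde q|^2\,\one\big(|\tilde q|\ge\sqrt n/T\big)\,d\theta\Big]\le\sqrt n\,T^{-3/2+o(1)}.
\]
The degree of $\tilde q$ is at most $2K$. By Bernstein's inequality, $|\tilde q|\ge\frac12\|\tilde q\|_\infty$ on an arc of length $1/(2K)$. If $\|\tilde q\|_\infty\ge\frac12\sqrt n\,T^{-3/4+\eps}$, the integral is thus at least $\sqrt n\,T^{-3/2+2\eps-o(1)}$. Markov's inequality completes the proof.
\end{proof}

\section{Lower bound}\label{sec:lower}

\begin{prop}\label{prop:lower}
For fixed $\eps'\in(0,\frac14)$, a.a.s.\ there is a point $z$ with $\frac12\le|z|\le1$ and $\arg z\in[\frac12,\frac52]$ such that $|q(z)|\ge\sqrt n\,T^{-3/4-\eps'}$.
\end{prop}

Fix a small $\eps$ and put $s_0=\eps\Lam$ and $s_1=T-\eps\Lam$, so that $N=e^{s_1}$. We divide the cycles into three ranges:
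\[
w^{(1)}_\theta=w_\theta\one_{0,s_0},\qquad w^{(2)}_\theta=w_\theta\one_{s_0,T-L},\qquad w_\theta^{(3)}=w_\theta\,e^{-\ell/N}\one(\ell\ge N_1).
\]

\begin{lemma}[Factorization]\label{lem:fact}
A.a.s.,
$\max_\theta\big|Z(e^{-\ell/N}w_\theta)-\prod_{j=1}^3Z(w^{(j)}_\theta)\big|\le\sqrt n/T$.
\end{lemma}

\begin{lemma}[Short cycles]\label{lem:short}
For each $\delta>0$ there is an integer $m=m(\delta,\kappa)$ with the following property. If $(2m+3)\eps<1$, then $\min_{\theta\in\Theta}|Z(w_\theta^{(1)})|\ge T^{-2m\eps}$ with probability at least $1-\delta-o(1)$.
\end{lemma}

\begin{prop}[Long cycles]\label{prop:long}
A.a.s.\ there is $\theta\in\Theta$ with
\[
|Z(w^{(2)}_\theta)Z(w^{(3)}_\theta)|\ge\sqrt n\,T^{-3/4-2\eps-o(1)}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Given $\delta$, take $m$ from Lemma \ref{lem:short} and choose $\eps$ with $(2m+3)\eps<\eps'$. With probability at least $1-\delta-o(1)$, the three statements give a point $\theta\in\Theta$ at which
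\[
Z(e^{-\ell/N}w_\theta)=\int q\big(e^{-1/N+i(\theta+s/K)}\big)\hat\chi(s)\,ds
\]
has modulus at least $\sqrt n\,T^{-3/4-(2m+3)\eps}$. By Proposition \ref{prop:upper} and the maximum principle, the range $|s|>K/2$ contributes $o(1)$ a.a.s. Since $\hat\chi$ is integrable, some $|s|\le K/2$ gives the required point. Now let $\delta\to0$.
\end{proof}

\subsection{Factorization and short cycles}

\begin{proof}[Proof of Lemma \ref{lem:fact}]
Expand the expected squared modulus of the difference into four mixed moments. After padding with zero weights, the four tuples agree for $\ell\ge N_1$. In each tuple at most two weights are nonzero at a given $\ell$, so each has
\[
\Psi=\sum_\ell e^{-2\ell/N}/\ell+O(N_1/N).
\]
By Proposition \ref{prop:mom}(b),(c), the second moment is at most $\sqrt n\,e^{-cL}$. The difference is a polynomial in $e^{i\theta}$ of degree at most $6K$. Its squared maximum is at most $6K+1$ times its mean square, and Markov's inequality finishes the proof.
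\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:short}]
For $m\ge3$ let $V(\theta)=\prod_{\zeta^m=1}Z(\zeta w_\theta^{(1)})$. Comparison with the zero tuple in Proposition \ref{prop:mom}(c) gives $R=1+O(e^{-cL})$ for the first and second moments of $V$. We have $\prod_\zeta(1+x\zeta w_\theta(\ell))=1-x^me^{im\ell\theta}$. So the exponents $\Psi$ for $\E V(\theta)$ and $\E V(\theta)\overline{V(\theta')}$ are
\[
-\sum_{\ell<T^\eps}\frac{\beta_m^\ell}\ell e^{im\ell\theta},\qquad
\sum_{\ell<T^\eps}\frac{\beta_{2m}^\ell e^{im\ell(\theta-\theta')}-\beta_m^\ell(e^{im\ell\theta}+e^{-im\ell\theta'})}\ell .
\]
Both have $C^2$ norm $O_\kappa(m^2\kappa^m)$. Hence there are numbers $\delta_m\to0$, depending only on $m$ and $\kappa$, such that
\[
\|V(\theta)-1\|_{L^2}\le\delta_m+O(e^{-cL}),\qquad\|V(\theta)-V(\theta')\|_{L^2}\le\delta_m|\theta-\theta'|+O(e^{-cL}).
\]

Take a grid of mesh $1/\lceil T\rceil$ in $\Theta$. Summing increments shows that the maximum of $|V-1|$ on the grid has mean at most $2\delta_m+o(1)$. Choose $m$ with $4\delta_m\le\delta$. Then $|V|\ge\frac12$ on the grid with probability at least $1-\delta-o(1)$.

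By Lemma \ref{lem:sup}, a.a.s.\ every factor of $V$ is bounded by $T^{2\eps}$ and has derivative bounded by $T^{3\eps}$. Throughout $\Theta$ we then have
\[
|Z(w^{(1)}_\theta)|\ge\tfrac12T^{-2(m-1)\eps}-T^{3\eps-1}\ge T^{-2m\eps}.\qedhere
\]
\end{proof}

\subsection{The first moment}

We turn to Proposition \ref{prop:long}. Our tilt is slightly subcritical on the first scales and slightly supercritical on the last. Let $\eta=\Lam^{-1/2}$ and define
\[
\lambda(t)=\begin{cases}1-\eta,&s_0\le t<L,\\1,&L\le t<T-L,\\1+\eta,&T-L\le t<s_1,\end{cases}
\qquad h(t)=\int_{s_0}^t(1-\lambda),
\]
with $\lambda=0$ elsewhere. Then $h\ge0$ on $[s_0,s_1]$ and $h(s_1)=0$. Put
\[
u_\theta(\ell)=\lambda(\log\ell)a_\theta(\ell),\qquad u_{\theta,t}=u_\theta\one_{s_0,t},\qquad\widetilde S_\theta(t)=Y(u_{\theta,t})-\|u_{\theta,t}\|^2 .
\]
For $L\le t\le T-L$ we have $\widetilde S_\theta(t)=\widetilde S_\theta(L)+S_\theta(t)$. Since $\eta^2L=o(\Lam)$, \eqref{cov1} gives
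\begin{equation}\label{unorm}
\tfrac12\|u_{\theta,t}\|^2=t-s_0-2h(t)+o(\Lam).
\end{equation}

For a real weight $u$ let $M(u)=Z(u/2)^2e^{-\|u\|^2/4}$. For a bounded number of real damped weights, Proposition \ref{prop:mom}(a) gives
\begin{equation}\label{Mmom}
\E\prod_iM(u_i)=(1+o(1))\exp\sum_{i<j}\ip{u_i}{u_j}.
\end{equation}
In particular $M(u_\theta)$ is a damped tilt with shift $u_\theta$. Write $\Phi_\theta=\Phi_\theta^-$ and $p=p^-$. Proposition \ref{prop:gauss}(a) gives $\E[M(u_\theta)\Phi_\theta]\sim p$. Let $\Q_\theta$ be the probability measure with density proportional to $M(u_\theta)\Phi_\theta$.

Bisect each of the intervals $[s_0,L]$, $[t_k,t_{k+1}]$ and $[T-L,s_1]$ repeatedly, until its pieces have length in $(\frac12,1]$. Let $\cT$ be the set of all endpoints. With $y=\Lam^{0.95}$, define
\[
f(t)=\begin{cases}y,&t\le L,\\2\Lam,&L<t<T-L,\\3y-\frac32\Lam,&t\ge T-L,\end{cases}
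\]
and
\[
M^-_{\theta,t}=M\big(-u_{\theta,t}\one(\ell<N_1)\big)\,M\big(-u_{\theta,t}\one(\ell\ge N_1)\big).
\]
Let $\cG_\theta$ be the event that
\begin{gather}
M^-_{\theta,t}\ge\tfrac1{16}\exp\big(-Y(u_{\theta,t})-\tfrac12\|u_{\theta,t}\|^2\big)\quad\text{for all }t\in\cT,\label{G1}\\
\widetilde S_\theta(t)\le f(t)\quad\text{for all }t\in\cT,\label{G2}\\
\log|Z(w_\theta^{(2)})Z(w_\theta^{(3)})|\ge s_1-s_0-\tfrac34\Lam-3y.\label{G3}
\end{gather}

\begin{lemma}\label{lem:good}
Uniformly for $\theta\in\Theta$, we have $\Q_\theta(\cG_\theta)=1-o(1)$.
\end{lemma}

\begin{proof}
Let $F=M(u_\theta)$. As $\Phi_\theta\le1$ and $p\ge T^{-2}$, an event of negligible $\P_F$-probability also has negligible $\Q_\theta$-probability. So we may assume $\cL(a)$ for any given $O(T)$ early weights.

Next let $a$ be a damped weight that vanishes for $e^L\le\ell<N_1$. It is orthogonal to all $b_k$, and $\|a\|=O(\sqrt L)=O(\Lam^{0.9})$. Proposition \ref{prop:gauss}(b) and Lemma \ref{lem:exp} show that
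\begin{equation}\label{ends}
\cL(a)\quad\text{and}\quad|\bar Y(\re a)|\le y
\end{equation}
hold outside $\Q_\theta$-probability $O(L^2T^{-\eps/12}+e^{-c\Lam^{0.05}})$. We may therefore assume \eqref{ends} for any given $O(L)$ weights of this kind. These two observations give \eqref{G1}.

On the support of $\Phi_\theta$ we have
\begin{equation}\label{onsupp}
S_\theta(t_k)\le\Lam-2g_k\quad(0\le k\le D),\qquad|S_\theta(t_D)+\tfrac32\Lam|\le2 .
\end{equation}
Together with \eqref{ends}, this gives \eqref{G2} for $t\le L$ and for $t\ge T-L$.

For the other times, fix a block $[t_k,t_{k+1})$ of length $\Delta$ and let $b=a_\theta\one_{t_k,t_{k+1}}$. For a subinterval $[s,t)$ put
\[
a^{s,t}=a_\theta\one_{s,t}-\frac{\|a_\theta\one_{s,t}\|^2}{\|b\|^2}\,b .
\]
This weight is early, is orthogonal to all $b_j$, and is additive in the interval. If $[s,t)$ arises from $j$ bisections in the construction of $\cT$, then $\max(1,\|a^{s,t}\|)\le2\sqrt{\Delta2^{-j}}$. Apply \eqref{tail} under $\Q_\theta$ with $x=\Lam^{0.04}2^{j/4}$ to all such intervals in all blocks. The total failure probability is at most
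\[
CD\sum_{j\ge0}2^j\exp(-2\Lam^{0.04}2^{j/4})+CTU^{-c}=o(1).
\]
For $t\in\cT$ in the block, $[t_k,t)$ is a union of at most one interval of each generation. By \eqref{gk}, we may thus assume $|\bar Y(a^{t_k,t})|\le C\Lam^{0.04}\sqrt\Delta\le g_k$. Now $S_\theta(t)-\bar Y(a^{t_k,t})$ is a convex combination of $S_\theta(t_k)$ and $S_\theta(t_{k+1})$. So \eqref{onsupp} gives $S_\theta(t)\le\Lam$, which completes \eqref{G2}.

For \eqref{G3}, let $a=\re(w_\theta^{(2)}+w_\theta^{(3)})$. Partial summation gives $\ip{w^{(j)}_\theta}{w^{(j)}_\theta}=O(1)$. By \eqref{logZ}, the left side of \eqref{G3} is $\ip a{u_\theta}+\bar Y(a)+O(1)$. Here
\[
\ip a{u_\theta}=\int_{s_0}^{s_1}\lambda+O(1)=s_1-s_0+O(1).
\]
By \eqref{ends} and \eqref{onsupp}, $\bar Y(a)\ge\frac12S_\theta(t_D)-2y\ge-\frac34\Lam-1-2y$. This proves \eqref{G3}.
\end{proof}

\subsection{The second moment}

\begin{proof}[Proof of Proposition \ref{prop:long}]
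Let
\[
\mathcal N=\int_\Theta M(u_\theta)\Phi_\theta\one_{\cG_\theta}\,d\theta.
\]
Lemma \ref{lem:good} gives $\E\mathcal N\sim p$. We show that $\E\mathcal N^2\le(1+o(1))p^2$. Then $\mathcal N>0$ a.a.s.\ by Cauchy--Schwarz, and \eqref{G3} gives the proposition.

Let $\Gamma(\theta,\theta')$ be the expected product of the integrands at $\theta$ and $\theta'$, and let $\tau=\log(1/|\theta-\theta'|)$ be the branching time. We first record a decoupling estimate. Suppose that $\tau\le L/2+1$ and that a tilt $F$ has shift $a_\theta+a_{\theta'}$ for $e^L\le\ell<N_1$. By \eqref{cov2}, the weights $b_k$ at the two angles have inner products $O(e^{-L/2})$. Also, the arguments of the trapezoids in $\Phi_\theta\Phi_{\theta'}$ differ from the variables $\bar Y(b_k)$ by $O(e^{-L/2})$, which changes the product negligibly. Proposition \ref{prop:gauss}(a), with two independent Brownian motions, gives
\begin{equation}\label{decouple}
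\E_F[\Phi_\theta\Phi_{\theta'}]\sim p^2.
\end{equation}

\emph{Separated pairs.} If $\tau\le s_0$, drop both events $\cG$ and take $F=M(u_\theta)M(u_{\theta'})$. By \eqref{Mmom}, \eqref{cov2} and \eqref{decouple},
\[
\Gamma(\theta,\theta')\le(1+o(1))\exp(Ce^{\tau-s_0})\,p^2.
\]
As $s_0\to\infty$, these pairs contribute at most $(1+o(1))p^2$.

If $\tau>s_0$, let $t$ be the largest element of $\cT$ with $t\le\tau$. On $\cG_\theta$, \eqref{G1} and \eqref{G2} give
\[
1\le16\,M^-_{\theta,t}\exp\big(f(t)+\tfrac32\|u_{\theta,t}\|^2\big).
\]
The tilt $F=M(u_\theta)M(u_{\theta'})M^-_{\theta,t}$ has shift $u_\theta-u_{\theta,t}+u_{\theta'}$. By \eqref{Mmom},
\[
\E F\sim\exp\big(-\|u_{\theta,t}\|^2+\ip{u_\theta-u_{\theta,t}}{u_{\theta'}}\big).
\]
The inner product vanishes if $t=s_1$. Otherwise $\tau\le t+1$, and it is $O(1)$ by \eqref{cov2}. The pairs with a given $t$ have measure at most $2e^{-t}$. By \eqref{unorm}, they contribute at most
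\begin{equation}\label{contrib}
T^{-\eps+o(1)}\,e^{f(t)-2h(t)}\,\sup\E_F[\Phi_\theta\Phi_{\theta'}],
\end{equation}
where the supremum is over these pairs.

\emph{Early-branching pairs.} If $t\le L/2$, then $f(t)=o(\Lam)$ and \eqref{decouple} applies. So \eqref{contrib} is at most $T^{-\eps+o(1)}p^2$. There are $O(L)$ such times.

\emph{Intermediate-branching pairs.} If $L/2<t<T-L/2$, then $h(t)\ge\frac13\Lam^{1.3}$ and $f(t)\le2\Lam$. Bounding $\Phi_\theta\Phi_{\theta'}$ by $1$, we find that these $O(T)$ times contribute $o(p^2)$ in total.

\emph{Late-branching pairs.} If $t\ge T-L/2$, the shift equals $a_{\theta'}$ for $e^L\le\ell<N_1$. Hence $\E_F[\Phi_\theta\Phi_{\theta'}]\le\E_F\Phi_{\theta'}\le2p$. Moreover $e^{f(t)}=T^{-3/2+o(1)}\le pT^{o(1)}$ by Lemma \ref{lem:barrier}. Again \eqref{contrib} is at most $T^{-\eps+o(1)}p^2$, and there are $O(L)$ such times.

Summing the four contributions proves the second moment bound.
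\end{proof}

\section{Mixed moments}\label{sec:moments}

This section proves Proposition \ref{prop:mom}.

\subsection{An exact formula}

Expand $\prod_iZ(w_i)$ over tuples of families $(\mathcal C_1,\dots,\mathcal C_r)$, and call $i$ the \emph{color} of $\mathcal C_i$. The union of the families is a digraph, in which each edge $e$ is labeled by the set $S(e)$ of colors using it. The expected product of the entries vanishes unless every label has size at least two. In that case it equals $\prod_e(\beta_{|S(e)|}/n)$.

A weakly connected component in which all in-degrees and out-degrees equal one is a cycle with a constant label. The union of the remaining components is the \emph{core}. For a core $G$ let $v(G)$ and $e(G)$ be its numbers of vertices and edges, and let $s(G)=e(G)-v(G)$ be its \emph{excess}. Because of the cutoff $\chi$, we may restrict to cores in which each color has total length at most $2K$. These have $e(G)\le2rK$.

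Relabel the vertices of a configuration with $v$ vertices by $[v]$, preserving their order. The choice of vertex set and the powers of $n$ then give the factor
\[
\frac{(n)_v}{n^v}\cdot\frac{n^{-s(G)}}{v!}.
\]
For all integers $v\ge0$, Cauchy's formula gives
\[
\frac{(n)_v}{n^v}=\frac{n!\,e^n}{2\pi n^n}\int_{-\pi}^\pi e^{i\psi_0v}\exp\big(n(e^{i\psi_0}-1-i\psi_0)\big)\,d\psi_0 .
\]
The density here has modulus at most $C\sqrt n\,e^{-cn\psi_0^2}$. Likewise write
\[
\chi(|\mathcal C_j|/K)=\int e^{i\psi_j|\mathcal C_j|}K\hat\chi(K\psi_j)\,d\psi_j.
\]
The product of these $r+1$ measures is a complex measure $\nu$ with
\begin{equation}\label{nu}
\int d\nu=1,\qquad\int e^{\sqrt{\varrho}}\,d|\nu|\le C,\qquad\text{where }\varrho=\sqrt n\sum_{j=0}^r|\psi_j| .
\end{equation}

The summand now factors over components. There are finitely many cores, and the sum over cycle components converges absolutely. Since there are $(\ell-1)!$ directed cycles on $\ell$ labeled vertices, the exponential formula gives
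\begin{equation}\label{exact}
R(\bw)=\int e^{\Delta(\psi)}H(\psi)\,d\nu(\psi),
\end{equation}
where
\[
\Delta(\psi)=\sum_\ell\frac1\ell\sum_{|S|\ge2}\beta_{|S|}^\ell\Big(e^{i\ell(\psi_0+\sum_{j\in S}\psi_j)}-1\Big)\prod_{j\in S}w_j(\ell).
\]
Here $H(\psi)$ is $1$ plus a sum over nonempty cores $G$ with vertex set $[v(G)]$. The term of $G$ is a unimodular factor, independent of $\bw$, times
\[
\frac{n^{-s(G)}}{v(G)!}\prod_e\beta_{|S(e)|}\prod_j\ \prod_{\gamma\subset G\text{ of color }j}w_j(|\gamma|).
\]

\subsection{Counting cores}

Let $\omega(G)$ be the modulus of the last expression with every weight replaced by $B$. Let $j(G)$ be the number of colored cycles of $G$ shorter than $N_1$, and put $J=e^{L/(10r)}$.

\begin{lemma}\label{lem:cores}
For $s,x\ge1$ we have
\begin{equation}\label{core1}
\sum_{s(G)=s,\ e(G)\le x}\omega(G)\le\Big(\frac{Cx^2}{sn}\Big)^s .
\end{equation}
Moreover,
\begin{equation}\label{core2}
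\sum_{e(G)\le2rK}J^{j(G)}\omega(G)\le T^C .
\end{equation}
\end{lemma}

\begin{proof}
The degree of a vertex is the sum of its in-degree and out-degree, both of which are positive. A \emph{branch vertex} has degree at least three. Since $\sum(\deg-2)=2s$, a nonempty core has $s\ge1$ and has $b\le2s$ branch vertices. These cut the core into $s+b\le3s$ directed \emph{segments}, each with a constant label. Every colored cycle is a union of segments, so there are at most $3rs$ colored cycles.

Call a segment \emph{free} if its label has size two. At a vertex of degree three, one edge carries the disjoint union of the other two labels, so at most two segment ends are free. Hence every branch vertex has at most $2(\deg-2)$ free ends. Call it \emph{deficient} if at least two of its ends are not free; it then has at most $\deg-2\le2(\deg-2)-1$ free ends. If there are $\mathsf f$ free segments and $\mathsf d$ deficient vertices, it follows that
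\begin{equation}\label{free}
\mathsf f\le2s-\mathsf d/2 .
\end{equation}

The \emph{skeleton} of a core records its branch vertices, numbered by $[b]$ in increasing order, and the labels and endpoints of its segments. Segments leaving a given vertex have disjoint labels, so they can be told apart. A skeleton and a list of segment lengths correspond to at most $v!/b!$ cores on $[v]$. To specify a skeleton, choose the outgoing labels at each vertex and then the endpoint of each segment. Thus the number of skeletons of excess $s$, weighted by $1/b!$, is at most
\[
\sum_{b\le2s}\frac{C^bb^{s+b}}{b!}\le(Cs)^s.
\]

We may assume $s\le x$, since otherwise the sum in \eqref{core1} is empty. Use $\one(e(G)\le x)\le e^{s-se(G)/x}$ and sum over the segment lengths independently. A free segment contributes at most $\sum_{\ell\ge1}e^{-s\ell/x}\le x/s$. Any other segment contributes at most $\sum_\ell\kappa^\ell\le C$. By \eqref{free} the total is at most $n^{-s}(Cs)^s(x/s)^{2s}$, which is \eqref{core1}.

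For \eqref{core2} take $x=2rK$, $J_1=J^r=e^{L/10}$ and $s_*=x/(J_1^2N_1)$. If $s>s_*$, use $J^{j(G)}\le J_1^{3s}$ and \eqref{core1}. The cores of excess $s$ contribute at most
\[
(CJ_1^5xN_1/n)^s\le2^{-s}.
\]
Now let $s\le s_*$. A colored cycle shorter than $N_1$ either contains a free segment shorter than $N_1$, or has no free segment and so passes through a deficient vertex. Each segment or vertex lies on at most $r$ colored cycles. We may therefore bound $J^{j(G)}$ by charging a factor $J_1$ to each short free segment and each deficient vertex. A free segment now contributes at most $x/s+J_1N_1\le2x/s$, and a deficient vertex contributes $J_1\le(x/s)^{1/2}$. By \eqref{free}, the bound \eqref{core1} persists with a larger constant. Its sum over $s$ is at most $e^{Cx^2/n}\le T^C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mom}]
We use \eqref{exact}, \eqref{nu} and the elementary bound
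\begin{equation}\label{rot}
\sum_{\ell\ge1}\frac{e^{-\ell/M}}\ell|e^{i\ell\psi}-1|\le C\log(1+M|\psi|)\qquad(M\ge1).
\end{equation}

(a) By \eqref{rot}, $|\Delta|\le C\log(1+T^{-\eps}\varrho)$. Hence $|e^\Delta-1|\le CT^{-\eps}(1+\varrho)^C$. The term of a core is bounded by $\omega(G)e^{-e(G)/N}$. Group the cores by $k=\lceil e(G)/N\rceil$, and sum \eqref{core1} over $s$. This gives
\[
|H-1|\le\sum_{1\le k\le3rK/N}e^{1-k}\big(e^{Ck^2N^2/n}-1\big)\le CN^2/n,
\]
because $kN^2/n=o(1)$ in this range. Part (a) follows.

(b) Now \eqref{rot} with $M=2K$ gives $|e^\Delta|\le(\Lam(1+\varrho))^C$, and \eqref{core2} gives $|H|\le T^C$.

(c) It suffices to treat the case where $\bw'$ vanishes for $\ell<N_1$. Its functions $\Delta'$ and $H'$ obey the bounds in (b). By \eqref{rot} with $M=N_1$,
\[
|\Delta-\Delta'|\le CU^{2r}\log(1+e^{-L}\varrho)\le e^{-L/3}\sqrt\varrho .
\]
The difference $H-H'$ is the sum of the terms of $H$ with $j(G)\ge1$. Each is bounded by $U^{2j(G)}\omega(G)$, so \eqref{core2} gives $|H-H'|\le T^CU^2/J$. Substituting both bounds in \eqref{exact} proves (c).
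\end{proof}

\section{Gaussian approximation}\label{sec:gauss}

\begin{proof}[Proof of Lemma \ref{lem:exp}]
Let $\sigma=1+\|a\|$. For \eqref{exp} we may assume that $\sigma^4\delta^{1/12}$ is less than a small constant. Put $m=\lceil\delta^{-1/6}\rceil$, so that $m\ge2\sigma$. Consider the random entire function $E(\alpha)=\cE(\alpha a)$, for which $E(0)=1$ and $E'(0)=\bar Y(a)$.

For $|\alpha|=1/\sigma$ the hypothesis gives $\E_\Q|E(\alpha)|^2\le e^2+1<9$. The $k$th Taylor coefficient of $E$ therefore has $L^2(\Q)$ norm at most $3\sigma^k$. By Chebyshev's inequality, outside probability $C\sigma^4m^{-1/2}$ we have
\[
|\bar Y(a)|\le m^{1/4},\qquad|E(-1/m)-1+\bar Y(a)/m|\le m^{-3/2}.
\]
Consequently
\begin{equation}\label{smallstep}
E(-1/m)^m=\exp\big(-\bar Y(a)+O(m^{-1/2})\big).
\end{equation}

If $\alpha_1,\alpha_2,\alpha_3\in[-1,1]$ sum to zero, the hypothesis gives
\[
\E_\Q|E(\alpha_1)E(\alpha_2)E(\alpha_3)-1|^2\le3\delta .
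\]
Apply this to $(\frac{k+1}m,-\frac km,-\frac1m)$ and to $(\frac km,-\frac km,0)$ for $0\le k<m$. Outside probability $6m^5\delta=O(\delta^{1/6})$, all $2m$ products lie within $m^{-2}$ of $1$. Dividing them in pairs gives
\[
E\big(\tfrac{k+1}m\big)E\big(-\tfrac1m\big)=E\big(\tfrac km\big)\big(1+O(m^{-2})\big).
\]
Hence $E(1)E(-1/m)^m=1+O(1/m)$. With \eqref{smallstep} this proves \eqref{exp}.

For \eqref{tail}, apply \eqref{exp} to $\pm a/v$, and use Markov's inequality with $\E_\Q\cE(\pm a/v)^2\le9$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
Let $\Pi=\prod_{i\le6}\cE(a_i)$, where every $a_i$ is orthogonal to all $b_k$ and $\|\re a_*\|\le2$. Assume either that all $a_i$ are early, or that they and $F$ are damped. We show that
\begin{equation}\label{factor}
\E_F[\Phi\,\Pi]-p\,\E_F\Pi\quad\text{is negligible.}
\end{equation}
Part (a) is the case $\Pi=1$. Dividing by $\E_F\Phi$ then shows that $\E_\Q\Pi-\E_F\Pi$ is negligible, which gives (b).

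By \eqref{tiltmom} and Proposition \ref{prop:mom}, $\E_F|\Pi|^2\le C$. Write $\varphi_{I_k}(x)=\int e^{i\xi_kx}\hat\varphi_k(\xi_k)\,d\xi_k$, where
\[
|\hat\varphi_k(\xi_k)|\le C\min(\Lam^5,\Lam/\xi_k^2).
\]
There are $O(\Lam^{3/2})$ factors, so $\prod_k|\hat\varphi_k(\xi_k)|$ has integral $U^{o(1)}$. Its integral over $\max_k|\xi_k|>U$ is at most $U^{-1+o(1)}$. It thus suffices to prove that
\begin{equation}\label{cf}
\E_F[e^{i\bar Y(b)}\Pi]=\E e^{i\sum_k\xi_kG_k}\cdot\E_F\Pi+O(e^{-cL}),\qquad b=\sum_k\xi_kb_k,
\end{equation}
whenever all $|\xi_k|\le U$.

The weight $ib$ is early. By \eqref{tiltmom}, $\E_F|\cE(ib)|^4\le C$. Together with \eqref{exp}, this shows that $\cE(ib)-e^{i\bar Y(b)}$ has $L^2(\P_F)$ norm $O(e^{-cL})$. By Cauchy--Schwarz we may replace $e^{i\bar Y(b)}$ with $\cE(ib)$ in \eqref{cf}.

Since $\ip b{a_*}=0$, formula \eqref{tiltmom} and Proposition \ref{prop:mom}(c) give
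\[
\E_F[\cE(ib)\Pi]=e^{-\|b\|^2/2}\,\E_F\Pi+O(e^{-cL}).
\]
Finally, $\|b\|^2$ differs from the variance of $\sum_k\xi_kG_k$ by $O(\Lam^3U^2e^{-L/3})$. This proves \eqref{cf}, and hence \eqref{factor}.
\end{proof}

\section{Barrier probability estimates}\label{sec:barrier}

\begin{proof}[Proof of Lemma \ref{lem:barrier}]
The function $\tilde g=g-g_0$ vanishes at $L$ and $T-L$, and $\int(\tilde g')^2=O(\Lam^{0.6})$. Fix $x\in\R$ and $\alpha>1$. For any set $E$ of paths, the Cameron--Martin formula and H\"older's inequality give
\[
\P(B+x\tilde g\in E)\le\P(B\in E)^{1/\alpha}\exp(C_{x,\alpha}\Lam^{0.6}).
\]
The same holds with the two probabilities exchanged. Letting $\alpha\downarrow1$, we see that a shift by $x\tilde g$ preserves both upper and lower bounds of the form $T^{-3/2+o(1)}$.

If $\phi^+(B)>0$, then $B-2\tilde g$ belongs to the set $E$ of paths $\omega$ with
\[
\omega(t_k)\le2L^2-g_k\quad(0\le k\le D),\qquad\omega(t_D)\ge-2L^2 .
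\]
Condition on the values $B(t_k)$. By \eqref{gk}, with probability $1-O(De^{-c\Lam^{0.1}})$ the path stays within $g_k/2$ of its linear interpolation on every block. The reflection principle now gives
\[
\P(B\in E)\le2\,\P\big(\max B\le2L^2,\ B(t_D)\ge-2L^2\big)\le CL^6T^{-3/2}.
\]
This proves the bound on $p^+$.

The reflection principle also gives
\[
\P\big(\max B\le1,\ |B(t_D)+\tfrac32\Lam|\le1\big)\ge cT^{-3/2}.
\]
Shift by $-3\tilde g$ and use $1+3g_0\le\Lam$. We find that, with probability at least $T^{-3/2-o(1)}$, we have $B(t_k)\le\Lam-3g_k$ for all $k$ and $B(t_D)\in I^-_{D+1}$.

Suppose that in addition $B(t_k)<-\Lam\rho_k$ for some $k$. Then the increment of $B$ between $t_k$ and the nearer end of $[L,T-L]$ exceeds $\Lam\rho_k/2$ in modulus. That increment has variance at most $2\rho_k^2$, so this has probability $O(De^{-c\Lam^2})$. On the remaining event $\phi^-(B)=1$, which proves the bound on $p^-$.
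\end{proof}

\appendix

\section{Adding the mean}\label{sec:mean}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The quantity to be estimated is the maximum over the unit circle of $\log|q_\mu|$, where
\[
q_\mu(z)=\det\Big(I-zX-\frac{z\mu}n\mathsf J\Big)=q(z)-\mu z\,q^*(z),\qquad q^*(z)=\frac1n\sum_{i,j}\operatorname{adj}(I-zX)_{ij}.
\]
The diagonal terms of $q^*$ sum to $\sum_k(1-k/n)c_kz^k$. An off-diagonal term of degree $k$ is a signed monomial, given by a self-avoiding path from $i$ to $j$ and a family disjoint from it, with $k$ edges in total. There are $k\,(n)_{k+1}$ such monomials, and they are distinct, hence orthogonal.

The $k$th coefficient of $q^*-q$ therefore has second moment at most $(2k/n)e^{-k(k-1)/2n}$. Summing square roots gives
\[
\E\max_{|z|\le1}|q^*(z)-q(z)|\le Cn^{1/4}.
\]
So a.a.s.\ $|q_\mu(z)-(1-\mu z)q(z)|\le|\mu|n^{1/3}$ on the closed unit disc.

The upper bound now follows from Proposition \ref{prop:upper}. At the point supplied by Proposition \ref{prop:lower} we have $|1-\mu z|\ge c(1+|\mu|)$, since $\mu$ is real. The maximum principle gives the lower bound.
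\end{proof}

\begin{proof}[Proofs of Theorem \ref{thm:ER} and Corollary \ref{cor:dense}]
For a polynomial of degree $n$, the maximum moduli on circles of radii $r_1\le r_2$ have ratio between $1$ and $(r_2/r_1)^n$. Multiplying the radius by $1+O(1/n)$ thus changes the logarithm of the maximum by $O(1)$.

For Theorem \ref{thm:ER}, let $\sigma=\sqrt{d(1-d/n)}$. Apply Theorem \ref{thm:main} to $X=(A-\frac dn\mathsf J)/\sigma$ and $\mu=d/\sigma$. Assumption \ref{assu} holds with $\kappa=d^{-1/2}$, and $\sigma=\sqrt d\,(1+O(1/n))$.

For Corollary \ref{cor:dense}, replace by zero the entries of $M$ of modulus greater than $\sqrt n/2$. As the fourth moment is finite, a.a.s.\ no entry changes. The truncated entries have mean $o(n^{-3/2})$ and variance $1+o(1/n)$. After centering and normalizing, Theorem \ref{thm:main} applies with $\kappa=2/3$ and $\mu=o(1)$.
\end{proof}

\begin{thebibliography}{99}

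\bibitem{ALR} M. Aizenman, J. L. Lebowitz and D. Ruelle. Some rigorous results on the Sherrington--Kirkpatrick spin glass model. \emph{Comm. Math. Phys.} 112 (1987).

\bibitem{ABB} L.-P. Arguin, D. Belius and P. Bourgade. Maximum of the characteristic polynomial of random unitary matrices. \emph{Comm. Math. Phys.} 349 (2017).

\bibitem{Ba} D. Banerjee. Contiguity and non-reconstruction results for planted partition models: the dense case. \emph{Electron. J. Probab.} 23 (2018).

\bibitem{BZ} A. Basak and O. Zeitouni. Outliers of random perturbations of Toeplitz matrices with finite symbols. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem{BCG} C. Bordenave, D. Chafa\"i and D. Garc\'ia-Zelada. Convergence of the spectral radius of a random matrix through its characteristic polynomial. \emph{Probab. Theory Related Fields} 182 (2022).

\bibitem{Br} M. Bramson. Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 31 (1978).

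\bibitem{CFG} Y. Cai, X. Fang and F. Guo. Critical characteristic-polynomial chaos for complex iid matrices. arXiv:2611.01794.

\bibitem{CMN} R. Chhaibi, T. Madaule and J. Najnudel. On the maximum of the C$\beta$E field. \emph{Duke Math. J.} 167 (2018).

\bibitem{CL1} G. Cipolloni and B. Landon. Maximum of the characteristic polynomial of i.i.d.\ matrices. \emph{Comm. Pure Appl. Math.} 78 (2025).

\bibitem{CL2} G. Cipolloni and B. Landon. Gaussian multiplicative chaos for i.i.d.\ matrices. arXiv:2605.29962.

\bibitem{CG} N. A. Cook and H. Gu. On the maximum of Poissonian log-correlated fields. arXiv preprint, November 2026.

\bibitem{CZ} N. A. Cook and O. Zeitouni. Maximum of the characteristic polynomial for a random permutation matrix. \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{Co} S. Coste. Sparse matrices: convergence of the characteristic polynomial seen from infinity. \emph{Electron. J. Probab.} 28 (2023).

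\bibitem{CLZ} S. Coste, G. Lambert and Y. Zhu. The characteristic polynomial of sums of random permutations and regular digraphs. \emph{Int. Math. Res. Not.} (2024).

\bibitem{FS} O. N. Feldheim and S. Sodin. A universality result for the smallest eigenvalues of certain sample covariance matrices. \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{FHK} Y. V. Fyodorov, G. A. Hiary and J. P. Keating. Freezing transition, characteristic polynomials of random matrices, and the Riemann zeta function. \emph{Phys. Rev. Lett.} 108 (2012).

\bibitem{La} G. Lambert. Maximum of the characteristic polynomial of the Ginibre ensemble. \emph{Comm. Math. Phys.} 378 (2020).

\bibitem{Lu} Z. Lu. Spectral extremes under exact cycle conditioning. arXiv:2609.13331, version of November 30, 2026.

\bibitem{MM} B. Mallein and P. Mi{\l}o\'s. Maximal displacement of a supercritical branching random walk in a time-inhomogeneous random environment. \emph{Stochastic Process. Appl.} 129 (2019).

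\bibitem{PZ1} E. Paquette and O. Zeitouni. The maximum of the CUE field. \emph{Int. Math. Res. Not.} (2018).

\bibitem{PZ2} E. Paquette and O. Zeitouni. The extremal landscape for the C$\beta$E ensemble. arXiv preprint, 2022.

\end{thebibliography}

\end{document}
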